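\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dgr}{d_{\textup{gr}}}
\newcommand{\st}{\textup{st}}
\newcommand{\Tree}{\textup{\textsf{Tree}}}
\newcommand{\be}{\mathbf e}
\newcommand{\su}{\mathsf u}

\begin{document}
\title{Planar random surfaces in high-dimensional lattices are branched polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Weingarten's planar random surfaces, which are quadrangulations of the sphere mapped to $\Z^d$ with every face on a plaquette. Durhuus, Fr\"ohlich and Jonsson argued in 1984 that these surfaces degenerate to branched polymers. They assumed that the susceptibility diverges, which was known only for $d=\infty$. We prove their prediction for every $d\geq 1000$. The number of rooted surfaces of area $n$ is of order $n^{-3/2}g_c^{-n}$, the susceptibility and mass exponents are $1/2$ and $1/4$, and the string tension stays positive at the critical point. Moreover, a uniform surface converges to the Brownian continuum random tree, embedded in $\R^d$ by the Brownian snake. All of this follows from a description of the surface as a critical Galton--Watson tree of exponentially small components.
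\end{abstract}

\noindent{\bf Key words:} Random surface, quadrangulation, branched polymer, Galton--Watson tree, continuum random tree, Brownian snake, tangle.\\
{\bf Subject Classification:} 60D05; 05C80; 60J80; 60F17; 82B41.

\section{Introduction}
\subsection{Overview}
This paper is about the surface analog of simple random walk on $\Z^d$. A walk is a path whose edges are mapped to links of the lattice. A \emph{planar random surface} is a quadrangulation of the sphere whose faces are mapped to plaquettes, with overlaps allowed. The model was introduced by Weingarten~\cite{We} as a lattice version of the bosonic string, and was studied further in~\cite{EK,DFJ1}; see also the book~\cite{ADJ}.

Durhuus, Fr\"ohlich and Jonsson~\cite{DFJ2} predicted that large surfaces collapse to thin tree-like objects, as the mean-field theory of~\cite{DPS} suggests. They derived the susceptibility exponent $1/2$, the mass exponent $1/4$ and a non-vanishing string tension under hypotheses, the main one being that the susceptibility diverges at the critical point. This hypothesis is supported by numerical work, see e.g.~\cite{KO}, and it holds in the limit $d=\infty$. To our knowledge it has not been proved in any finite dimension. It is not a formality: for uniform quadrangulations without an embedding, the susceptibility stays finite.

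We prove the prediction, with no hypotheses, for all $d\geq1000$ (Theorems~\ref{thm:exp} and~\ref{thm:area}). We also identify the joint scaling limit of the intrinsic metric and the embedding (Theorem~\ref{thm:scaling}). The prediction is made for low dimensions too, and we do not settle the range $2\leq d<1000$.

Our approach comes from the work of Baur and Richier~\cite{BR} on quadrangulations with a long boundary, which builds on~\cite{CK}. They read the composition identity between general and simple boundaries as the law of a Galton--Watson \emph{tree of components}. The tree-like geometry then follows from the fact that this tree is critical and has exponential moments. We use the tree of components obtained by cutting a surface along its $2$-cycles (Theorem~\ref{thm:tree}). This decomposition goes back to Tutte~\cite{Tu} and is the one used in~\cite{DFJ2}. For maps without an embedding, its probabilistic form was developed in~\cite{AB,St,FS}.

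In~\cite{BR}, criticality is checked on explicit generating functions. No such formulas are known here, and the main new ingredient is an estimate that replaces them (Proposition~\ref{prop:key}). Put $q=2(d-1)$. We must show that the number of surfaces with $n$ faces and no $2$-cycle grows at a rate below $\sqrt{3q}$. The true rate is at least $\sqrt q$ (Remark~\ref{rem:necklace}), so there is never more than a factor $\sqrt3$ to spare, however large $d$ is. We therefore decompose once more, along $4$-cycles. The series and parallel parts are handled by the tangle equations of~\cite{ST,ZJ}. For the remaining polyhedral parts, we show that they contain too few strands to compete.

In related multi-matrix models, tree-like diagrams are known to dominate the large-dimension expansion order by order~\cite{Fe,BCTV}. This does not exclude an earlier singularity of the full series in a fixed dimension. Branched polymer limits have also been proved for Fortuin--Kasteleyn maps with parameter above four~\cite{Feng,OA} and for a discrete model of supercritical Liouville quantum gravity~\cite{BGS}. Those proofs use exact encodings that are not available for lattice surfaces.

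\bigskip
\noindent{\bf Structure of the paper}\newline
After fixing notation, we state our results in Section~\ref{sec:results}. Section~\ref{sec:trees} collects known facts on random trees, and Section~\ref{sec:enc} describes surfaces by means of strands, components and tangles. Section~\ref{sec:struct} contains the main estimate and the proof of the tree structure. The limit results are deduced in Section~\ref{sec:limits}.

\subsection{Notation and definitions}
\subsubsection{Quadrangulations}
A \emph{quadrangulation} $Q$ is a finite planar map whose faces all have degree four. It is rooted at an oriented edge. The origin of this edge is denoted by $\rho$, and the face on its left is the \emph{root face}. We write $|Q|$ for the number of faces and $\dgr$ for the graph distance. Then $Q$ has $2|Q|$ edges and is bipartite. It is \emph{simple} if it has no $2$-cycle.

\subsubsection{Lattice surfaces}
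Let $d\geq2$ and $q=2(d-1)$, and let $\su_1,\dots,\su_d$ be the unit vectors. Edges of $\Z^d$ are called \emph{links}, and unit squares \emph{plaquettes}. A \emph{surface} is a pair $S=(Q,\phi)$, where $\phi:V(Q)\to\Z^d$ sends the four successive corners of each face to the four successive corners of a plaquette. Unless we say otherwise, the root edge is sent to $(0,\su_1)$. We put $|S|=|Q|$ and call $S$ simple if $Q$ is.

Let $a_n$ be the number of surfaces with $n$ faces and $b_n$ the number of simple ones. The \emph{empty surface} is a single edge, and we set $a_0=b_0=1$. Let
\[
G(g)=\sum_{n\geq0}a_ng^n,\qquad B(y)=\sum_{n\geq0}b_ny^n .
\]
We will see that $a_n=0$ for odd $n$. For even $n$, $S_n=(Q_n,\phi_n)$ denotes a uniform surface with $n$ faces. All limits in $n$ are taken along even integers.

\subsubsection{Observables}
The \emph{susceptibility} is $\chi(g)=\sum_n na_ng^n$. The \emph{two-point function} at a link $\ell$ and the \emph{mass} are
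\begin{align*}
\mathcal G_g(\ell)&=\sum_{S:\,|S|>0}g^{|S|}\,\#\{\text{edges of $S$ mapped to }\ell\},\\
m(g)&=\sup\Big\{r\geq0:\sum_\ell \mathcal G_g(\ell)e^{r\ell_1}<\infty\Big\},
\end{align*}
where $\ell_1$ is the first coordinate of the midpoint of $\ell$.

Fix an $L\times M$ lattice rectangle in a coordinate plane. A \emph{spanning disc} is a rooted planar map with an outer face of degree $2(L+M)$, together with a map to $\Z^d$. Its inner faces are quadrangles sent to plaquettes as above, and its outer contour is sent to the contour of the rectangle, started at a given corner. The \emph{Wilson loop} $W_g(L,M)$ is the sum of $g^{\#\text{inner faces}}$ over all spanning discs.

\section{Statements of the main results}\label{sec:results}
\subsection{Critical behavior}
Our first result gives the exponents predicted in~\cite{DFJ2}.

\begin{thm}\label{thm:exp}
Let $d\geq1000$. There are constants $g_c,C,C'>0$, depending on $d$, such that
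\[
a_n\sim C\,n^{-3/2}g_c^{-n}\qquad\text{as }n\to\infty,
\]
and, as $g\uparrow g_c$,
\[
\chi(g)\sim C'(g_c-g)^{-1/2},\qquad m(g)\asymp(g_c-g)^{1/4}.
\]
Moreover, $g_c^{-2}\sim 512\,d/27$ as $d\to\infty$.
\end{thm}

Although the mass vanishes at $g_c$, the string tension does not.

\begin{thm}\label{thm:area}
Let $d\geq1000$. There are $\tau>0$ and $C<\infty$ such that for all $g\leq g_c$ and $L,M\geq1$,
\[
W_g(L,M)\leq\exp\big(-\tau LM+C(L+M)\big).
\]
\end{thm}

\subsection{Scaling limits}
Let $\be$ be a normalized Brownian excursion, $d_\be$ the pseudo-metric of the continuum random tree $\cT_\be$, and $Z$ the head of the $d$-dimensional Brownian snake driven by $\be$; see Section~\ref{sec:trees}.

\begin{thm}\label{thm:scaling}
Let $d\geq1000$. There are constants $\alpha,\beta>0$ with the following property. One can order the edges of $Q_n$ and choose an endpoint $v_j$ of the $j$th edge so that, with $v_0=\rho$,
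\[
\left(\frac{\dgr(v_{\lfloor2ns\rfloor},v_{\lfloor2nt\rfloor})}{\alpha n^{1/2}},\
\frac{\phi_n(v_{\lfloor2nt\rfloor})}{\beta n^{1/4}}\right)_{s,t\in[0,1]}
\xrightarrow{(d)}\big(d_\be(s,t),Z_t\big)_{s,t\in[0,1]}
\]
for the topology of uniform convergence.
\end{thm}

Every vertex is within distance one of some $v_j$, and a uniform side of a uniform face is a uniform edge. We thus obtain the following.

\begin{corollary}
For $d\geq1000$, the following convergences hold jointly in distribution. The space $(V(Q_n),\alpha^{-1}n^{-1/2}\dgr)$ tends to $\cT_\be$ in the Gromov--Hausdorff sense. The set $\beta^{-1}n^{-1/4}\phi_n(V(Q_n))$ tends to $Z([0,1])$ in the Hausdorff sense. The normalized area measure of the rescaled surface tends to the occupation measure of $Z$, which is the integrated super-Brownian excursion.
\end{corollary}

\subsection{Tree structure}
Cutting a surface $S$ along its $2$-cycles produces simple surfaces, called \emph{blocks}, which are arranged along a plane tree $\Tree(S)$. A vertex carrying a block with $k$ faces has $2k$ children. The definition is given in Section~\ref{sec:comp}.

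\begin{thm}\label{thm:tree}
Let $d\geq1000$. The radius of convergence of $B$ exceeds $(3q)^{-1/2}$, and the equation $2yB'(y)=B(y)$ has a unique solution $y_c\in(0,(3q)^{-1/2}]$. The law
\[
\nu(2k)=b_ky_c^k/B(y_c),\qquad k\geq0,
\]
has mean one and small exponential moments. The tree $\Tree(S_n)$ is a Galton--Watson tree with offspring law $\nu$ conditioned to have $2n+1$ vertices. Given this tree, the blocks are independent uniform simple surfaces of the prescribed sizes.
\end{thm}

The theorem rests on an estimate for abstract quadrangulations. Draw in each face of $Q$ the two arcs joining the midpoints of opposite sides. These arcs form closed curves, called \emph{strands}. Let $\st(Q)$ be their number.

\begin{prop}\label{prop:key}
Let $q\geq1998$ and $y_1=0.578\,q^{-1/2}$. For $0\leq y\leq y_1$,
\[
\sum_{Q\textup{ simple},\ |Q|\geq2}q^{\st(Q)-1}y^{|Q|}\ \leq\ \min\big(1,\ qy^2+Cq^{-5/6}\big),
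\]
where $C$ is an absolute constant.
\end{prop}

Note that $0.578^2>1/3$, so that $y_1>(3q)^{-1/2}$.

\begin{remark}\label{rem:necklace}
A closed chain of $k\geq3$ circles, each crossing its two neighbors twice, is the strand system of a simple quadrangulation with $2k$ faces. By Lemma~\ref{lem:strands} below it carries $q^{k+o(k)}$ surfaces. Hence the radius of convergence of $B$ is at most $q^{-1/2}$.
\end{remark}

\begin{remark}
Apart from the asymptotics in $d$, the proofs of Theorems~\ref{thm:exp},~\ref{thm:scaling} and~\ref{thm:tree} work for every $d\geq2$ for which $B$ converges at some $y>(3q)^{-1/2}$.
\end{remark}

\section{Random trees}\label{sec:trees}
\subsection{The continuum random tree and the Brownian snake}
For $s,t\in[0,1]$, let
\[
d_\be(s,t)=\be_s+\be_t-2\min_{[s\wedge t,\,s\vee t]}\be .
\]
The continuum random tree is the quotient $\cT_\be=[0,1]/\{d_\be=0\}$. Given $\be$, the process $Z$ is continuous, centered and Gaussian, with $Z_0=0$. Its $d$ coordinates are independent and satisfy $\E[(Z^i_s-Z^i_t)^2\mid\be]=d_\be(s,t)$.

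\subsection{Galton--Watson trees}
Let $\nu$ be an offspring law with mean one, variance $\sigma^2>0$ and small exponential moments, whose support generates $4\Z$. Let $\cT$ be the associated Galton--Watson tree, and let $\cT_n$ be $\cT$ conditioned to have $2n+1$ vertices. List the vertices of $\cT_n$ in lexicographic order as $w_0,\dots,w_{2n}$. We write $|w|$ for the height of $w$ and $d_{\cT_n}$ for the tree distance. We use three known facts.

First, by the Otter--Dwass formula and the local limit theorem (see~\cite{Ja}),
\begin{equation}\label{eq:size}
\P(\#\cT=2n+1)\sim\frac{1}{\sigma\sqrt\pi}\,n^{-3/2}.
\end{equation}
Second, by Aldous' theorem~\cite{Al,MM}, we have for uniform convergence
\begin{equation}\label{eq:crt}
\frac{\sigma}{2\sqrt{2n}}\,d_{\cT_n}(w_{\lfloor2ns\rfloor},w_{\lfloor2nt\rfloor})\xrightarrow{(d)}d_\be(s,t).
\end{equation}
Third, the H\"older seminorms of order $1/3$ of the rescaled height processes are tight; see~\cite{Ma}, and~\cite{Gi,JM} for the contour process. Since $d_{\cT_n}(w_j,w_k)$ differs by at most $2$ from $|w_j|+|w_k|-2\min_{j\leq l\leq k}|w_l|$, it follows that
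\begin{equation}\label{eq:holder}
\max_{j\neq k}\ \frac{d_{\cT_n}(w_j,w_k)}{n^{1/6}|j-k|^{1/3}}\quad\text{is tight.}
\end{equation}

\section{Encodings of surfaces}\label{sec:enc}
\subsection{Strands}
Each edge of $Q$ is crossed exactly once by the union of the strands, and each face contains exactly one crossing. A strand that does not cross itself is a Jordan curve, so it splits the vertices into two sides.

\begin{lemma}\label{lem:strands}
If $Q$ carries a surface, then no strand of $Q$ crosses itself. If no strand of $Q$ crosses itself, the surfaces on $Q$ are in bijection with the choices of an axis $i(\lambda)\in\{1,\dots,d\}$ and a sign $\varepsilon(\lambda)=\pm1$ for each strand $\lambda$, such that crossing strands have different axes and the strand of the root edge receives $(1,+1)$. The bijection is given by
\begin{equation}\label{eq:phi}
\phi(v)=\sum_{\lambda\textup{ separates $v$ from }\rho}\varepsilon(\lambda)\,\su_{i(\lambda)}.
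\end{equation}
In particular, $Q$ carries at most $q^{\st(Q)-1}$ surfaces, and none if $|Q|$ is odd.
\end{lemma}

\begin{proof}
Opposite sides of a plaquette are translates of each other. So $\phi$ has the same increment along all edges that cross a given strand from left to right. The two arcs in a face carry orthogonal increments, hence belong to distinct strands with different axes. Summing increments along a path gives~\eqref{eq:phi}. Conversely,~\eqref{eq:phi} sends each face to a plaquette when crossing strands have different axes.

The union of the strands is connected. We can therefore list them, starting from the strand of the root edge, so that each crosses an earlier one. This leaves at most $q$ choices for each strand after the first. Finally, two Jordan curves cross an even number of times.
\end{proof}

The only simple quadrangulation with two faces is the $4$-cycle, which we call the \emph{pillow}. It has two strands, so $b_2=q$.

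\subsection{The tree of components}\label{sec:comp}
We recall Tutte's decomposition~\cite{Tu}; see~\cite{FS} for a detailed account for quadrangulations. Each $2$-cycle of $Q$ bounds a region that does not contain the root face. Collapsing each maximal such region to an edge gives a simple rooted quadrangulation, the \emph{core}. Orient each edge of the core away from its root vertex. This is unambiguous because the core is bipartite. Gluing together the two boundary edges of a collapsed region turns it into a quadrangulation, rooted at the glued edge with the orientation just chosen. An edge of the core that does not come from a region is assigned the empty quadrangulation. Conversely, any rooted quadrangulations may be cut open along their root edges and inserted into the edges of the core.

The two edges of a $2$-cycle have the same image under $\phi$. Hence a non-empty surface is equivalent to a simple surface with some number $k\geq1$ of faces, together with $2k$ arbitrary surfaces rooted on the images of its edges. For each oriented link, we fix a lattice isometry that sends it to $(0,\su_1)$, and we use it to normalize surfaces rooted on this link. We get
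\begin{equation}\label{eq:comp}
G(g)=B\big(gG(g)^2\big).
\end{equation}

Iterating the decomposition defines $\Tree(S)$. Its root $\varnothing$ carries the core and has one child for each edge of the core. The children are ordered by a fixed rule that depends only on the rooted quadrangulation underlying the core. Leaves carry the empty surface. This is a bijection between surfaces with $n$ faces and plane trees with $2n+1$ vertices in which each vertex has an even number $2k$ of children and carries a simple surface with $k$ faces.

Each vertex $w\neq\varnothing$ corresponds to a closed region $R(w)$ of $Q$. This region is bounded by a $2$-cycle, or is a single edge if $w$ is a leaf. Its two \emph{poles} $w^-,w^+\in V(Q)$ are the origin and the end of the corresponding oriented edge. The poles of $\varnothing$ are the origin $\rho$ and the end of the root edge. Inserting a surface into an edge adds exactly the edges of that surface. So the pairs $\{w^-,w^+\}$ for $w\neq\varnothing$ list the edges of $Q$ with multiplicity.

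A closed curve crosses a cycle an even number of times. Hence the boundary of $R(w)$ is crossed by a single strand, which we call $\lambda(w)$. Every other strand lies entirely inside or entirely outside $R(w)$. It follows that the strands of a block extend to distinct strands of $Q$ which split the vertices of the block in the same way, and that no other strand of $Q$ separates two vertices of the block.

\subsection{Diagrams and tangles}\label{sec:tangles}
The dual of a rooted simple quadrangulation with at least two faces is called a \emph{diagram}. It is a $4$-regular planar map with a root vertex and no $2$-edge cut. The strands are the closed trails that go straight at every vertex.

Removing the root vertex leaves a \emph{tangle}, with four legs NW, NE, SE, SW. The set of tangles is invariant under rotation by a quarter turn. A tangle contains two open strands and some closed ones. Its \emph{type} is $\times$ if NW is joined to SE, it is $=$ if NW is joined to NE, and it is $\parallel$ if NW is joined to SW. The \emph{horizontal sum} of two tangles joins the two eastern legs of the first to the two western legs of the second. Vertical sums are defined by rotation.

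A diagram is \emph{polyhedral} if it has at least six vertices and every $4$-edge cut isolates a single vertex. Such diagrams have no loops or multiple edges. They are the medial maps of $3$-connected planar maps, and the smallest is the octahedron. We need two classical results~\cite{Tu,MS}; see~\cite{ST} for the language of tangles.

\medskip\noindent
{\bf (A)} Every tangle is of one of the following four kinds:
\begin{itemize}
\item a single vertex;
\item the horizontal sum of a tangle that is not itself a horizontal sum and an arbitrary tangle;
\item the rotation of such a sum by a quarter turn;
\item a \emph{polyhedral tangle}, obtained from a polyhedral diagram by removing the root vertex and replacing every other vertex by a tangle.
\end{itemize}

\noindent
{\bf (B)} The number $p_k$ of rooted polyhedral diagrams with $k$ vertices satisfies
\[
\sum_kp_ku^{k-1}=u\left(\frac{1-u}{1+u}-\frac{(1+U)^4}{(1+2U)^3}\right),\qquad U=u(1+U)^2,
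\]
with radius of convergence $1/4$. At $u=1/4$ we have $U=1$, so
\begin{equation}\label{eq:540}
\sum_kp_k4^{-(k-1)}=\frac14\Big(\frac35-\frac{16}{27}\Big)=\frac1{540}.
\end{equation}

\section{Proofs of the structural properties}\label{sec:struct}
\subsection{Loops in polyhedral diagrams}
A tangle inserted at a vertex of a diagram pairs the four half-edges at that vertex. The pairing is either the \emph{straight} one or one of two \emph{turning} ones. A choice of pairing at every vertex partitions the edges into closed trails, which we call \emph{loops}. The \emph{cost} of a loop is its number of straight passages plus twice its number of turning passages.

\begin{lemma}\label{lem:cost}
In a polyhedral diagram, every loop has cost at least $6$, with one exception: the diagram is the octahedron, and the loop is a $4$-cycle that goes straight at each of its vertices.
\end{lemma}

\begin{proof}
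Take a loop with $j$ straight and $k$ turning passages, where $j+2k\leq5$. The diagram is a simple graph and the loop has length at most five. So the loop is a cycle, and $j+k\geq3$.

A straight passage leaves one unused half-edge on each side of the cycle. A turning passage leaves two on the same side. All degrees are even, so the number of half-edges pointing to a given side is even. Thus $j$ is even, and $(j,k)$ equals $(2,1)$ or $(4,0)$.

If $(j,k)=(2,1)$, one side of the triangle receives exactly two half-edges. If this side contains vertices, they are cut off by at most two edges. If not, the two half-edges form an edge parallel to an edge of the triangle. Both are impossible.

If $(j,k)=(4,0)$, each side receives one half-edge from each vertex of the cycle. If a side contained no vertex, its half-edges would form two non-crossing chords parallel to edges of the cycle. So each side contains a non-empty set of vertices that is cut off by at most four edges. This set must be a single vertex, joined to the four vertices of the cycle. The diagram is then the octahedron.
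\end{proof}

\subsection{The main estimate}
\begin{proof}[Proof of Proposition~\ref{prop:key}]
Give a tangle the weight $y^{\#\text{vertices}}q^{\#\text{closed strands}}$. For each type $*$, let $\Gamma_*$ be the total weight of the tangles of that type. Let $H_*$ be the contribution of horizontal sums, $K_*$ that of all other tangles, and $\Pi_*$ that of polyhedral tangles. A quarter turn exchanges the types $=$ and $\parallel$, so $\Gamma_\parallel=\Gamma_=$ and $\Pi_\parallel=\Pi_=$.

Put $t=q^{-1/2}\leq0.0224$ and let $y\leq0.578\,t$. We claim that
\begin{equation}\label{eq:claim}
\Gamma_\times\leq0.58\,t,\qquad\Gamma_=\leq0.54\,t^2,\qquad K_=\leq0.2\,t^2,\qquad K_\parallel\leq0.34\,t^2 .
\end{equation}
We prove this for the sums restricted to tangles with at most $N$ vertices, by induction on $N$. The case $N=0$ is trivial. The constituents of a tangle in (A) are smaller than the tangle. So in Steps 1 and 2 below, the left-hand sides are restricted to $N+1$ vertices and the right-hand sides to $N$ vertices, where~\eqref{eq:claim} is available.

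\medskip\noindent\emph{Step 1: Horizontal sums.}
In a horizontal sum, the types $=$ and $\times$ compose like the identity and the transposition. If one of the two terms has type $\parallel$, then so does the sum. A new closed strand appears exactly when both terms have type $\parallel$. Using $K_\times\leq\Gamma_\times$, we get
\begin{align*}
H_=&\leq K_=\Gamma_=+\Gamma_\times^2\leq(0.3364+0.108\,t^2)\,t^2\leq0.3365\,t^2,\\
H_\times&\leq K_=\Gamma_\times+\Gamma_\times\Gamma_=\leq0.4292\,t^3\leq0.0003\,t,\\
H_\parallel&\leq K_\parallel\big(\Gamma_\times+\Gamma_=+q\Gamma_=\big)+(K_=+\Gamma_\times)\Gamma_=\\
&\leq(0.1836+0.5104\,t+0.2916\,t^2)\,t^2\leq0.196\,t^2 .
\end{align*}

\noindent\emph{Step 2: Polyhedral tangles.}
Fix a polyhedral diagram and a pairing at each non-root vertex. Say that $n_1$ of these pairings are straight and $n_2$ are turning. The inserted tangles that realize them have total weight at most $\Gamma_\times^{n_1}\Gamma_=^{n_2}$. This must be multiplied by $q^l$, where $l$ is the number of loops that avoid the root.

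At the root, choose the pairing that closes each of the two open strands separately. It is straight for type $\times$ and turning for the other two types. There are now $l+2$ loops, of total cost at most $2n_1+4n_2+4$.

Suppose first that no loop is exceptional in the sense of Lemma~\ref{lem:cost}. Then
\[
l\leq\tfrac13n_1+\tfrac23n_2-\tfrac43 .
\]
Summing over pairings and diagrams, these configurations contribute at most $q^{-4/3}\sum_kp_ku^{k-1}$, where $u=q^{1/3}\Gamma_\times+2q^{2/3}\Gamma_=$. Since $q^{1/3}\geq12.59$ and $q^{1/6}\geq3.548$,
\[
u\leq0.58\,q^{-1/6}+1.08\,q^{-1/3}\leq0.1635+0.0858<\tfrac14 .
\]
By~\eqref{eq:540}, the contribution is at most $q^{-4/3}/540\leq0.0002\,t^2$.

Suppose now that some loop is exceptional. The diagram is then the octahedron, which has a single rooting, and the loop is one of its three equators. The remaining edges form four paths between the two other vertices, and hence at most two loops. Therefore $l\leq1$. For type $\times$, at least three non-root vertices of the equator are straight, which gives a contribution of at most $3q\Gamma_\times^3(\Gamma_\times+2\Gamma_=)^2$. For type $=$, the root is turning, so the equator is the one that avoids the root. This gives at most $q\Gamma_\times^4(\Gamma_\times+2\Gamma_=)$. As $\Gamma_\times+2\Gamma_=\leq0.61\,t$, we conclude that
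\[
\Pi_\times\leq\frac{q^{-4/3}}{540}+0.22\,t^3\leq0.001\,t,\qquad
\Pi_=\leq\frac{q^{-4/3}}{540}+0.07\,t^3\leq0.002\,t^2 .
\]

\noindent\emph{Step 3: Closing the induction.}
Vertical sums of types $\times$, $=$, $\parallel$ have total weights $H_\times$, $H_\parallel$, $H_=$, respectively. By (A), for tangles with at most $N+1$ vertices,
\begin{align*}
\Gamma_\times&\leq y+2H_\times+\Pi_\times\leq0.5796\,t,&
K_=&\leq H_\parallel+\Pi_=\leq0.198\,t^2,\\
\Gamma_=&\leq H_=+H_\parallel+\Pi_=\leq0.5345\,t^2,&
K_\parallel&\leq H_=+\Pi_=\leq0.3385\,t^2 .
\end{align*}
This proves~\eqref{eq:claim}.

Putting the root vertex back closes the open strands into two strands for type $\times$, and into one strand otherwise. So the sum in the proposition equals $y(q\Gamma_\times+2\Gamma_=)$, which is less than one by~\eqref{eq:claim}. Steps 1--3 also give $\Gamma_\times\leq y+O(q^{-4/3})$, and the second bound follows.
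\end{proof}

\subsection{Criticality of the tree of components}
\begin{proof}[Proof of Theorem~\ref{thm:tree}]
For $d\geq1000$ we have $q\geq1998$. By Lemma~\ref{lem:strands} and Proposition~\ref{prop:key}, $B(y_1)<\infty$. The equation $2yB'(y)=B(y)$ reads
\begin{equation}\label{eq:psi}
\sum_{k\geq1}(2k-1)b_ky^k=1 .
\end{equation}
On $[0,y_1)$, the left-hand side is continuous and increasing, vanishes at $0$, and is at least $3qy^2$. Hence there is a unique solution $y_c$, and $y_c\leq(3q)^{-1/2}<y_1$. The mean of $\nu$ is $2y_cB'(y_c)/B(y_c)=1$, and $\nu$ has small exponential moments because $y_c<y_1$. Its support generates $4\Z$, since $b_2>0$ and $b_k=0$ for odd $k$.

Sample a Galton--Watson tree $\cT$ with offspring law $\nu$. Give each vertex with $2k$ children an independent uniform simple surface with $k$ faces, and glue these blocks together. A given surface with $n$ faces is obtained with probability
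\begin{equation}\label{eq:boltz}
\frac{y_c^n}{B(y_c)^{2n+1}}=\frac{g_c^n}{B(y_c)},\qquad\text{where } g_c:=\frac{y_c}{B(y_c)^2}.
\end{equation}
This depends only on $n$. Conditioning on $\#\cT=2n+1$ therefore gives a uniform surface with $n$ faces.
\end{proof}

Since $\cT$ is almost surely finite,~\eqref{eq:boltz} also gives $G(g_c)=B(y_c)$. In particular,
\begin{equation}\label{eq:yg}
y(g):=gG(g)^2\leq y_c<y_1\qquad\text{for all }g\leq g_c .
\end{equation}

\section{Proofs of the limit results}\label{sec:limits}
From now on $d\geq1000$. Given~\eqref{eq:yg}, our treatment of the mass and of the string tension follows the ideas of~\cite{DFJ2}.

\subsection{The critical exponents}
\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By~\eqref{eq:boltz} and~\eqref{eq:size},
\[
a_n=B(y_c)\,g_c^{-n}\,\P(\#\cT=2n+1)\sim\frac{B(y_c)}{\sigma\sqrt\pi}\,n^{-3/2}g_c^{-n}.
\]
The asymptotics of $\chi$ follow by summation.

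By~\eqref{eq:psi}, $y_c$ minimizes $B(y)^2/y$ on $(0,y_1]$. On this interval we have $0\leq B(y)-1-qy^2\leq Cq^{-5/6}$ by Proposition~\ref{prop:key}. Hence, as $d\to\infty$,
\[
\frac1{g_c\sqrt q}\longrightarrow\min_{0<x\leq0.578}\frac{(1+x^2)^2}{x}=\sqrt{\frac{256}{27}},
\]
which is the last claim.

It remains to treat the mass. Let $g\in[g_c/2,g_c)$, $y=y(g)$ and $\theta=2yB'(y)/B(y)$. Define a Markov chain $(L_h)_{h\geq0}$ on links, started at $\{0,\su_1\}$, as follows. From a link $\ell$, choose a pair made of a simple surface rooted on $\ell$ and one of its edges, with probability proportional to $y^k$, where $k\geq1$ is the number of faces. Then move to the image of this edge. Reversing the root edge shows that the transition law does not depend on the orientation given to $\ell$.

The edges of a surface correspond to the non-root vertices $w$ of its tree. We decompose along the ancestral line of $w$. An ancestor whose block has $k$ faces contributes $g^kG(g)^{2k-1}=y^k/B(y)$, and the subtree above $w$ contributes $G(g)$. Therefore
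\begin{equation}\label{eq:green}
\mathcal G_g(\ell)=G(g)\sum_{h\geq1}\theta^h\,\P(L_h=\ell).
\end{equation}
Summing over $\ell$ gives $\theta<1$ and $2\chi(g)=G(g)\theta/(1-\theta)$. Thus $1-\theta\asymp(g_c-g)^{1/2}$.

Let $\Delta$ be the increment of the first coordinate of the midpoint in one step from $\ell$. The point reflection in the midpoint of $\ell$ is a lattice isometry, so $\Delta$ is symmetric. We have $|\Delta|\leq2k$, and $k$ has exponential tails uniformly in $g$, by~\eqref{eq:yg}. Pillows ensure that $\P(|\Delta|\geq1/2)$ is bounded below. So there are $c,C,r_0>0$, independent of $g$ and $\ell$, such that
\[
\E[e^{r\Delta}]\geq1+cr^2\quad\text{for all }r,\qquad
\E[e^{r\Delta}]\leq1+Cr^2\quad\text{for }|r|\leq r_0 .
\]
By~\eqref{eq:green}, the series defining $m(g)$ diverges if $\theta(1+cr^2)\geq1$. It converges if $r\leq r_0$ and $\theta(1+Cr^2)<1$. Hence $m(g)\asymp(1-\theta)^{1/2}\asymp(g_c-g)^{1/4}$.
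\end{proof}

\subsection{The area law}
\begin{proof}[Proof of Theorem~\ref{thm:area}]
It suffices to take $g=g_c$. Put $p=L+M$. The boundary of a spanning disc is a simple cycle, because its image is. Collapse the maximal regions that are bounded by $2$-cycles and do not contain the outer face. This gives a simple spanning disc. If it has $k$ inner faces, it has $2k+p$ edges, and each of them may be filled with an arbitrary surface. Writing $c_k$ for the number of simple spanning discs with $k$ inner faces, we get
\[
W_{g_c}(L,M)=G(g_c)^p\sum_kc_k\,y_c^k .
\]
Project a disc onto the plane of the rectangle. Its boundary winds once around each of the $LM$ unit squares, so each square is covered by a face. Thus $c_k=0$ for $k<LM$.

Now take the rooted map underlying a simple spanning disc. Glue a ring of $2p$ quadrangles around it, and join a new vertex to every second vertex of the new boundary. The result is a simple quadrangulation $Q$ with $k+3p$ faces. We root it at the new vertex, in a position fixed relative to the root of the disc. For given $p$, this construction is injective.

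The increments of $\phi$ across the strands that reach the boundary of the disc are prescribed. Each closed strand of the disc leaves at most $q$ choices, as in Lemma~\ref{lem:strands}. These closed strands are strands of $Q$, and the ring carries one more. So the map underlies at most $q^{\st(Q)-1}$ spanning discs. Proposition~\ref{prop:key} now gives $\sum_kc_ky_1^k\leq y_1^{-3p}$, whence
\[
W_{g_c}(L,M)\leq\big(G(g_c)\,y_1^{-3}\big)^{p}\,(y_c/y_1)^{LM}.
\]
The theorem follows with $\tau=\log(y_1/y_c)>0$.
\end{proof}

\subsection{Convergence to the Brownian snake}
Let $D_0=\dgr$. For $1\leq i\leq d$, let $D_i(u,v)$ be the number of strands with axis $i$ that separate $u$ from $v$. These are pseudo-metrics, and $D_1+\dots+D_d\leq D_0$. We first show that each of them is close to a multiple of the tree distance, by a spinal argument in the style of~\cite{MM,St,FS}.

\begin{lemma}\label{lem:add}
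Let $w\neq\varnothing$. Let $u$ be a vertex of $R(w)$, and let $v$ be a vertex that is not in the interior of $R(w)$. Then, for $0\leq i\leq d$,
\[
0\leq D_i(u,w^-)+D_i(w^-,v)-D_i(u,v)\leq2 .
\]
\end{lemma}

\begin{proof}
A path from $u$ to $v$ visits a pole of $w$, and the two poles are adjacent. This settles the case $i=0$. For $i\geq1$, the middle expression is twice the number of strands of axis $i$ that separate $w^-$ from both $u$ and $v$. A strand inside $R(w)$ cannot separate $w^-$ from $v$, and a strand outside cannot separate $w^-$ from $u$. Only $\lambda(w)$ remains.
\end{proof}

Consider the unconditioned decorated tree $\cT$ from~\eqref{eq:boltz}. The ancestral line of a vertex is a sequence of \emph{steps}, each consisting of a normalized block and one of its edges. A \emph{spine} is a sequence of independent steps, in which a step with $k\geq1$ faces has probability $y_c^k/B(y_c)$. These probabilities sum to one because $\nu$ is critical. By the branching property, for any $f\geq0$,
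\begin{equation}\label{eq:spine}
\E\sum_{w\in\cT:\,|w|=h}f(\text{ancestral line of }w)=\E\,f(\text{first $h$ steps of the spine}).
\end{equation}

\begin{lemma}\label{lem:lln}
For $0\leq i\leq d$, the quantity $F_i(w)=D_i(\rho,w^-)$ depends only on the ancestral line of $w$. Let $F_{i,h}$ be its value after $h$ steps of the spine. There are constants $\kappa_0>0$ and $\kappa_1=\dots=\kappa_d>0$ such that for all $r\geq2$ and $h\geq1$,
\[
\E\,|F_{i,h}-\kappa_ih|^r\leq C_r\,h^{r/2}.
\]
\end{lemma}

\begin{proof}
Let $w'$ be a child of $w$. We start with $i=0$. Suppose that $\dgr(\rho,w^+)=\dgr(\rho,w^-)+1$, as is the case for $w=\varnothing$. Then a geodesic from $\rho$ to any vertex of the block of $w$ can be routed through $w^-$. Distances between vertices of the block are the same in the block as in $Q$, since a detour between two poles can be replaced by an edge. So $F_0(w')-F_0(w)$ is the distance from $w^-$ to $w'^-$ in the block. Our orientation rule then gives $\dgr(\rho,w'^+)=\dgr(\rho,w'^-)+1$, and the induction continues.

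For $i\geq1$, define the \emph{state} of $w$ as the pair formed by the axis of $\lambda(w)$ and the indicator that $\lambda(w)$ separates $\rho$ from $w^-$. The only strands that contribute to $F_i(w')-F_i(w)$ are the strands of the block of $w$ that have axis $i$ and separate $w^-$ from $w'^-$. Those other than $\lambda(w)$ lie inside $R(w)$, so each contributes $+1$. The strand $\lambda(w)$ contributes $+1$ or $-1$ according to the indicator. In the same way, the state of $w'$ is determined by the state of $w$ and by the block, with its axes and its marked edge.

Along the spine, the states therefore form a finite Markov chain. Given the past, the law of the next state and of the increments of all the $F_i$ depends only on the current state. The increments are at most $2k$ in absolute value, so they have moments of all orders. A pillow, with the marked edge on its second strand, leads to the state $(j,0)$ for any axis $j$ other than the current one. Hence the chain has a unique stationary law. Let $\kappa_i$ be the stationary mean increment of $F_i$. Symmetry between the axes gives $\kappa_1=\dots=\kappa_d$. Solving the Poisson equation of the chain expresses $F_{i,h}-\kappa_ih$ as a martingale plus a bounded term. The moment bound follows from Burkholder's inequality.

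It remains to prove positivity. Consider two consecutive steps through pillows. In the first, take the marked edge on the second strand $\lambda$, with the same origin as the root edge. In the second, take the marked edge that starts at the end of the root edge. Then $\lambda$ separates $\rho$ from the whole region of this last edge, and hence from all later poles on the spine. This pattern occurs with a fixed positive probability, independently in disjoint pairs of steps, and different occurrences give different strands. So $d\kappa_1>0$, and $\kappa_0\geq d\kappa_1$.
\end{proof}

\begin{prop}\label{prop:dist}
Let $\cT_n=\Tree(S_n)$. With probability tending to one, we have for all $0\leq i\leq d$ and all $w,z\in\cT_n$
\[
\big|D_i(w^-,z^-)-\kappa_i\,d_{\cT_n}(w,z)\big|\leq5n^{2/5}.
\]
\end{prop}

\begin{proof}
By~\eqref{eq:crt}, the height of $\cT_n$ is at most $n^{2/3}$ with high probability. We apply~\eqref{eq:size},~\eqref{eq:spine} and Lemma~\ref{lem:lln} with $r=60$. The probability that some $w\in\cT_n$ with $|w|\leq n^{2/3}$ satisfies $|F_i(w)-\kappa_i|w||>n^{2/5}$ is at most
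\[
Cn^{3/2}\cdot n^{2/3}\cdot n^{20}\cdot n^{-24}\longrightarrow0 .
\]
Since $\nu$ has exponential tails, a union bound and~\eqref{eq:size} show that with high probability no block has more than $\log^2n$ faces. We work on the intersection of these events.

If $w$ is an ancestor of $z$, Lemma~\ref{lem:add} gives $D_i(w^-,z^-)=F_i(z)-F_i(w)+O(1)$, and the claim follows. If neither is an ancestor of the other, let $w'$ and $z'$ be the children of their last common ancestor that lead to $w$ and $z$. Applying Lemma~\ref{lem:add} to $w'$ and $z'$, we get
\[
D_i(w^-,z^-)=F_i(w)-F_i(w')+F_i(z)-F_i(z')+D_i(w'^-,z'^-)+O(1).
\]
The vertices $w'^-$ and $z'^-$ lie in one block, so the last distance is $O(\log^2n)$. The claim follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
Let $v_j=w_j^-$, where $w_0,\dots,w_{2n}$ is the lexicographic order of $\cT_n$. Put $\alpha=2\sqrt2\,\kappa_0/\sigma$ and $\beta=(2\sqrt2\,\kappa_1/\sigma)^{1/2}$. By Proposition~\ref{prop:dist} and~\eqref{eq:crt}, we have jointly and uniformly in $s,t$
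\begin{equation}\label{eq:joint}
\frac{D_0(v_{\lfloor2ns\rfloor},v_{\lfloor2nt\rfloor})}{\alpha\sqrt n}\to d_\be(s,t),\qquad
\frac{D_i(v_{\lfloor2ns\rfloor},v_{\lfloor2nt\rfloor})}{\beta^2\sqrt n}\to d_\be(s,t)
\end{equation}
in distribution, for $1\leq i\leq d$.

Condition on $Q_n$ and on the axes of its strands. This determines the $v_j$ and the $D_i$. By Lemma~\ref{lem:strands}, the signs of the strands are then independent and uniform, except for the strand of the root edge. We randomize that sign as well, which changes $\phi_n$ by at most $2$. By~\eqref{eq:phi}, the coordinates $\phi_n^i$ are conditionally independent. Each increment $\phi_n^i(u)-\phi_n^i(v)$ is a sum of $D_i(u,v)$ independent uniform signs, and the conditional covariance of $\phi_n^i(u)$ and $\phi_n^i(v)$ is
\[
\tfrac12\big(D_i(\rho,u)+D_i(\rho,v)-D_i(u,v)\big).
\]
Lindeberg's theorem and~\eqref{eq:joint} give convergence of the finite-dimensional marginals to those of $Z$, jointly with the distances.

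It remains to prove tightness. By~\eqref{eq:holder} and Proposition~\ref{prop:dist}, for large $K$ and $n$ the event
\[
\dgr(v_j,v_k)\leq K\big(n^{1/6}|j-k|^{1/3}+n^{2/5}\big)\quad\text{for all }j,k
\]
has probability as close to one as we wish. It depends only on $Q_n$, and we argue conditionally on a configuration in this event. Let $J=\lceil n^{7/10}\rceil$. If $|j-k|\geq J$, the first term dominates the second, and Khintchine's inequality yields
\[
\E\,\big|n^{-1/4}(\phi_n(v_j)-\phi_n(v_k))\big|^{12}\leq C_K\,(|j-k|/n)^2 .
\]
By Kolmogorov's criterion, the rescaled linear interpolations of the values $\phi_n(v_j)$ at multiples of $J$ are tight. If $|j-k|\leq J$, then $\dgr(v_j,v_k)\leq3Kn^{2/5}$. Hoeffding's inequality and a union bound show that with high probability, all such pairs satisfy
\[
|\phi_n(v_j)-\phi_n(v_k)|\leq n^{1/5}\log n=o(n^{1/4}).
\]
So the interpolation error vanishes in the limit, and the proof is complete.
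\end{proof}

\end{document}
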